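\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tex}{t^{\mathrm{EX}}}
\newcommand{\trw}{t^{\mathrm{RW}}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{corr}[prop]{Corollary}

\title{Moment inequalities and mixing time for\\ symmetric exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The symmetric exclusion process, started from a given configuration, is at every time a strongly Rayleigh point process. We bound the centred moments of all orders of such point processes in terms of their first two intensity functions. We deduce Oliveira's conjecture for the exclusion process: on every finite weighted graph, the mixing time of $k$ exclusion particles is at most a universal constant times that of $k$ independent random walks. We also show that, when at most half of the vertices are occupied, this mixing time equals $(2\lambda)^{-1}\log k$ up to an error of the order of the uniform mixing time of one walk, $\lambda$ being the spectral gap of the walk. Cutoff on tori and boxes of every dimension follows as soon as $k$ tends to infinity.
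\end{abstract}

\section{Introduction}

The symmetric exclusion process \cite{Liggett} describes $k$ particles performing random walks on a weighted graph with $n$ vertices, jumps to occupied vertices being suppressed. Its law converges to the uniform distribution on the sets of $k$ vertices, and a basic question is to relate the speed of this convergence to the behaviour of a single walk. For the spectral gap, the answer was given by Caputo, Liggett and Richthammer \cite{CLR}: the two gaps are equal. For the mixing time in total variation, Oliveira \cite{Oliveira} conjectured that the exclusion process is never slower, up to a universal constant, than $k$ independent walks; see also \cite{HP}. This paper proves the conjecture, by viewing the configuration at a fixed time as a negatively dependent point process.

Our starting point is an idea of Poinas, Delyon and Lavancier \cite{PDL}. Adapting an argument of \cite{BS}, they showed that for an associated point process the covariance of two functionals is dominated by the covariance of the corresponding numbers of points. The $\alpha$-mixing coefficients, which involve all events, are thereby controlled by the first two intensity functions. This principle suits the exclusion process, whose first two intensity functions are governed by the dynamics of one and two particles. However, the inequality of \cite{PDL} is linear in the covariances, which is too weak to control the distance to equilibrium. In Section~\ref{sec:SR} we prove a multiplicative counterpart (Theorem~\ref{moment}) under the strong Rayleigh property of Borcea, Br\"and\'en and Liggett \cite{BBL}. It bounds all the harmonic components of the law of the point process by its first two intensity functions.

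Oliveira's conjecture is deduced in Section~\ref{sec:mix} (Theorem~\ref{main}). Let $\tau$ and $\lambda$ be the mixing time and the spectral gap of one walk. The earlier bounds that we know of are the following. Morris \cite{Morris} found the order of the mixing time on tori. Building on his chameleon process, Oliveira \cite{Oliveira} obtained the bound $O(\tau\log n)$ on all graphs. For regular graphs with equal rates, Hermon and Pymar \cite{HP} proved the bound $O(\lambda^{-1}\log n\log\log n)$, and they verified the conjecture under further conditions on the degree, the gap or the number of particles. Theorem~\ref{main} makes no assumption on the graph, the rates or $k$. Besides Section~\ref{sec:SR}, its proof uses the comparison with the complete graph introduced by Alon and Kozma \cite{AK}.

Section~\ref{sec:cutoff} is devoted to sharp asymptotics. We locate the mixing time from any initial configuration (Theorem~\ref{sharp}) and show that in the worst case, for $k\leq n/2$, it is
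$$\frac{\log k}{2\lambda}+O(\tau_\infty),$$
where $\tau_\infty$ is the uniform mixing time of one walk. Lower bounds of this form go back to Wilson \cite{Wilson}. Cutoff was proved on the complete graph in \cite{DS,LL}, and on the segment and the circle by Lacoin \cite{Lacoin1,Lacoin2}, whose arguments are specific to dimension one. Results for Euclidean lattices were announced in the preprint \cite{Chen}. On general graphs, the closest work is that of Salez \cite{Salez}, who used negative dependence to characterize cutoff for the process with reservoirs. There the equilibrium is a product measure and the number of particles is not conserved. Our result covers the conservative process on every sequence of graphs with $\lambda\tau_\infty=o(\log k)$.

\section{Strongly Rayleigh point processes and distance to uniformity}\label{sec:SR}

\subsection{Notation}

Throughout, $V$ is a set with $n\geq 2$ elements. A point process on $V$ is a random subset $X$ of $V$. We write $\eta_i$ for the indicator of the event $\{i\in X\}$ and $N(A):=\sum_{i\in A}\eta_i$. The first two intensity functions are $\rho_1(i):=\E[\eta_i]$ and $\rho_2(i,j):=\E[\eta_i\eta_j]$ for $i\neq j$. We define a symmetric matrix $C$ by
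$$C(i,j):=\rho_1(i)\rho_1(j)-\rho_2(i,j)\quad\text{for }i\neq j,\qquad C(i,i):=0.$$
Its principal submatrix indexed by $S\subset V$ is $C[S]$, and $\|C\|_{\HS}^2:=\sum_{i,j}C(i,j)^2$. The permanent is denoted by $\per$. Sums over $i,j$ or $i\neq j$ run over ordered pairs, and sums over $i<j$ run over unordered pairs. The centred moments of $X$ are
$$M(S):=\E\Big[\prod_{i\in S}(\eta_i-\rho_1(i))\Big],\qquad S\subset V.$$

For $1\leq k\leq n-1$, let $\Omega_k$ be the set of subsets of $V$ with $k$ elements, $\pi_k$ the uniform distribution on $\Omega_k$, and $\rho:=k/n$. The norm of $L^2(\pi_k)$ is $\|\cdot\|_2$. The total variation distance satisfies $\|\mu-\pi_k\|_{\TV}\leq\frac12\|\mu/\pi_k-1\|_2$. If the law $\mu$ of $X$ is carried by $\Omega_k$, then $\cov(\eta_i,N(V))=0$, that is,
\begin{equation}\label{sumrule}
\sum_jC(i,j)=\rho_1(i)(1-\rho_1(i)).
\end{equation}
For such a law we set
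\begin{equation}\label{chibeta}
\chi(\mu):=\frac1\rho\sum_i(\rho_1(i)-\rho)^2,\qquad \beta(\mu):=\frac1\rho\|C\|_{\HS}.
\end{equation}
When $\mu=\pi_k$, all the off-diagonal entries of $C$ are equal to
\begin{equation}\label{cbar}
\bar C:=\frac{\rho(1-\rho)}{n-1}\leq\frac\rho n,
\end{equation}
so that $\chi(\pi_k)=0$ and $\beta(\pi_k)\leq1$.

\subsection{The strong Rayleigh property}

\begin{defin}[\cite{BBL}]
A point process $X$ on $V$, or its law, is strongly Rayleigh (SR for short) if its generating polynomial $\E[\prod_{i\in X}z_i]$ does not vanish when all the $z_i$ have positive imaginary part.
\end{defin}

A deterministic set is SR. By Hurwitz's theorem we may set variables equal to $1$ or to $0$. Hence, if $X$ is SR, so is $X\cap S$, and so is $X$ conditioned on an event $\{N(D)=0\}$ of positive probability. It is proved in \cite[Section 4]{BBL} that SR point processes are negatively associated. In particular,
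\begin{equation}\label{negcor}
0\leq C(i,j)\leq\rho_1(i)\rho_1(j).
\end{equation}

On a finite set, the covariance inequality of \cite[Theorem 2.5]{PDL}, applied to $\eta_i$ and to the product of the other factors in $M(S)$, gives
$$|M(S)|\leq|\cov(\eta_i,N(S\setminus\{i\}))|\quad\text{for every }i\in S.$$
When the entries of $C$ are of order $1/n$, this bound is of order $1/n$ for each fixed size of $S$, whereas we need the order $n^{-|S|/2}$. The next theorem gains one factor for each point of $S$.

\begin{theo}\label{moment}
Let $X$ be an SR point process on $V$ and let $S\subset V$ have $m\geq1$ elements. Then
\begin{equation}\label{hadamard}
M(S)^2\leq\prod_{i\in S}|\cov(\eta_i,N(S\setminus\{i\}))|
\end{equation}
and
\begin{equation}\label{permanent}
M(S)^2\leq e^m\per(C[S]).
\end{equation}
\end{theo}

\begin{proof}
Given positive numbers $(r_i)_{i\in S}$, consider the real polynomial
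$$Q(z):=\E\Big[\prod_{i\in S}\big(1+zr_i(\eta_i-\rho_1(i))\big)\Big].$$
If $\Im z>0$, we can write
$$Q(z)=\prod_{i\in S}(1-zr_i\rho_1(i))\;\E\Big[\prod_{i\in X\cap S}z_i\Big],\qquad z_i:=\frac{1+zr_i(1-\rho_1(i))}{1-zr_i\rho_1(i)}.$$
Since $\Im z_i=r_i\,\Im z\,/|1-zr_i\rho_1(i)|^2>0$ and $X\cap S$ is SR, we have $Q(z)\neq0$. Thus $Q$ has only real roots, and $Q(z)=\prod_{l=1}^m(1+y_lz)$ for some real numbers $y_l$, possibly zero. Identifying the coefficients of $z$, $z^2$ and $z^m$ yields
$$\sum_ly_l=0,\qquad\sum_ly_l^2=\sum_{i,j\in S}C(i,j)r_ir_j,\qquad\prod_ly_l=M(S)\prod_{i\in S}r_i.$$
Fix $\delta>0$ and put $a_{ij}:=C(i,j)+\delta>0$ for $i,j\in S$. The inequality between the arithmetic and geometric means of the $y_l^2$ gives
\begin{equation}\label{amgm}
M(S)^2\prod_{i\in S}r_i^2\leq\Big(\frac1m\sum_{i,j\in S}a_{ij}r_ir_j\Big)^m.
\end{equation}

Take first $r_i=(\sum_{j\in S}a_{ij})^{-1/2}$. As $2r_ir_j\leq r_i^2+r_j^2$, the right-hand side of \eqref{amgm} is at most $1$. Letting $\delta\to0$ gives \eqref{hadamard}.

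Next, take for $r$ a minimizer of $\sum_{i,j}a_{ij}r_ir_j-2\sum_i\log r_i$ on $(0,\infty)^S$, which exists because the $a_{ij}$ are positive. The gradient vanishes at $r$, which means that the matrix $(r_ia_{ij}r_j)$ is doubly stochastic. The right-hand side of \eqref{amgm} is then equal to $1$. By the theorem of Egorychev and Falikman \cite{Egorychev,Falikman}, the permanent of a doubly stochastic $m\times m$ matrix is at least $m!/m^m\geq e^{-m}$. Therefore
$$M(S)^2\leq\prod_{i\in S}r_i^{-2}\leq e^m\per(a),$$
and \eqref{permanent} follows as $\delta\to0$.
\end{proof}

For a determinantal point process with Hermitian kernel, \eqref{hadamard} is Hadamard's inequality for the off-diagonal part of the kernel. The use of matrix scaling to pass to a permanent is borrowed from \cite{LSW}. The advantage of \eqref{permanent} is that it is easily summed over $S$.

\begin{corr}\label{summed}
If $X$ is SR then, for all $m\geq0$,
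$$\sum_{|S|=m}M(S)^2\leq(e\|C\|_{\HS})^m.$$
\end{corr}

\begin{proof}
Both sides equal $1$ for $m=0$. Let $m\geq1$. The entries of $C$ are non-negative, so allowing repeated indices gives
$$\sum_{|S|=m}\per(C[S])\leq\frac1{m!}\sum_{\sigma}\ \sum_{i_1,\dots,i_m\in V}\ \prod_{l=1}^mC(i_l,i_{\sigma(l)})=\frac1{m!}\sum_\sigma\ \prod_{c\text{ cycle of }\sigma}\tr(C^{|c|}),$$
where $\sigma$ runs over the permutations of $\{1,\dots,m\}$. Since $\tr(C)=0$ and $0\leq\tr(C^l)\leq\|C\|_{\HS}^l$ for $l\geq2$, each product is at most $\|C\|_{\HS}^m$. We conclude with \eqref{permanent}.
\end{proof}

\subsection{Application to the distance to the uniform distribution}

We recall the harmonic decomposition of $L^2(\pi_k)$ for $k\leq n/2$, see \cite{DS,Filmus,FM}. For $x\in\Omega_k$, let $x^{il}$ be the image of $x$ under the transposition of $i$ and $l$, and put
$$\mathcal E_{il}(f):=\frac12\sum_{x\in\Omega_k}\pi_k(x)\,(f(x^{il})-f(x))^2.$$
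For $0\leq j\leq k$, let $H_j$ be the space of polynomials $f=\sum_{|S|=j}a_S\prod_{i\in S}\eta_i$ such that $\sum_i\partial f/\partial\eta_i=0$. Viewed as functions on $\Omega_k$, they give an orthogonal decomposition $L^2(\pi_k)=H_0\oplus\dots\oplus H_k$ into irreducible representations of the symmetric group of $V$. For $f\in H_j$ we have
\begin{equation}\label{BL}
\sum_{i<l}\mathcal E_{il}(f)=j(n+1-j)\|f\|_2^2
\end{equation}
and, with the notation $(k)_j:=k(k-1)\cdots(k-j+1)$,
\begin{equation}\label{norm}
\|f\|_2^2=\frac{(k)_j(n-k)_j}{(n)_{2j}}\sum_{|S|=j}a_S^2\ \geq\ \Big(\frac\rho{2e^2}\Big)^j\sum_{|S|=j}a_S^2.
\end{equation}
By Schur's lemma, it suffices to check the equality in \eqref{norm} for $(\eta_1-\eta_2)\cdots(\eta_{2j-1}-\eta_{2j})$, where it is immediate. The inequality comes from $(k)_j\geq(k/e)^j$, $(n-k)_j\geq(n/(2e))^j$ and $(n)_{2j}\leq n^{2j}$.

The components of an SR density grow at most geometrically in $j$, at a rate that depends only on the two quantities \eqref{chibeta}.

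\begin{prop}\label{levels}
Let $k\leq n/2$, let $\mu$ be an SR law on $\Omega_k$, and let $h_j$ be the projection of $\mu/\pi_k$ on $H_j$. Write $\chi=\chi(\mu)$ and $\beta=\beta(\mu)$. For all $\theta>0$ such that $4e^3\beta\theta<1$,
$$\sum_{j=0}^k\theta^j\|h_j\|_2^2\leq\frac{\exp(4e^2\chi\theta)}{1-4e^3\beta\theta}.$$
\end{prop}

\begin{proof}
Let $(a_S)$ be the coefficients of $h_j$. A polynomial of $H_j$ is unchanged when the same constant is subtracted from all its variables. Hence
$$\|h_j\|_2^2=\E_\mu[h_j]=\sum_{|S|=j}a_S\widetilde M(S),\qquad\widetilde M(S):=\E_\mu\Big[\prod_{i\in S}(\eta_i-\rho)\Big].$$
The Cauchy--Schwarz inequality and \eqref{norm} give
$$\|h_j\|_2^2\leq\Big(\frac{2e^2}{\rho}\Big)^j\sum_{|S|=j}\widetilde M(S)^2.$$
With $u_i:=\rho_1(i)-\rho$, we have $\widetilde M(S)=\sum_{T\subset S}M(T)\prod_{i\in S\setminus T}u_i$, a sum of $2^j$ terms. By the Cauchy--Schwarz inequality and Corollary~\ref{summed},
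$$\sum_{|S|=j}\widetilde M(S)^2\leq2^j\sum_{m=0}^j\ \sum_{|T|=m}M(T)^2\,\frac{(\sum_iu_i^2)^{j-m}}{(j-m)!}\leq(2\rho)^j\sum_{m=0}^j(e\beta)^m\frac{\chi^{j-m}}{(j-m)!}.$$
Thus
$$\theta^j\|h_j\|_2^2\leq\sum_{m=0}^j(4e^3\beta\theta)^m\frac{(4e^2\chi\theta)^{j-m}}{(j-m)!},$$
and it remains to sum over $j$.
\end{proof}

\section{Mixing time of the exclusion process}\label{sec:mix}

Let $w_{ij}=w_{ji}\geq0$, $i\neq j$, be rates such that the pairs with $w_{ij}>0$ form a connected graph on $V$. The exclusion process with $k$ particles is the Markov process $(X_t)$ on $\Omega_k$ with generator
$$L_kf(x):=\sum_{i<j}w_{ij}\,(f(x^{ij})-f(x)).$$
Its semigroup $P_t=P_t^{(k)}$ is symmetric, so the density of $\mu P_t$ with respect to $\pi_k$ is $P_t(\mu/\pi_k)$. We put
$$d_k(t):=\max_{x\in\Omega_k}\|P_t(x,\cdot)-\pi_k\|_{\TV},\qquad\tex_k(\eps):=\inf\{t\geq0:d_k(t)\leq\eps\}.$$
For $k=1$ we get the random walk on $V$. Its kernel is denoted by $p_t(i,j)$ and its spectral gap by $\lambda$, and we write $\tau(\eps):=\tex_1(\eps)$ and $\tau:=\tau(1/4)$. The mixing time $\trw_k(\eps)$ of $k$ independent walks, a chain on $V^k$, is defined in the same way as $\tex_k(\eps)$. We use the standard inequalities (see \cite{LP})
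\begin{equation}\label{standard}
e^{-\lambda t}\leq2d_1(t),\qquad d_1(mt)\leq(2d_1(t))^m\quad\text{for integers }m\geq1,
\end{equation}
together with three known properties of the exclusion process.
\begin{enumerate}[label=(P\arabic*)]
\item If $\mu$ is SR, then so is $\mu P_t$ \cite[Theorem 5.2]{BBL}.\label{P1}
\item For $1\leq k\leq n-1$, the spectral gap of $L_k$ is $\lambda$ \cite{CLR}. Hence $\|P_tf\|_2\leq e^{-\lambda t}\|f\|_2$ if $f$ has mean zero.\label{P2}
\item For $l\leq k$, a uniformly chosen subset of $X_t$ with $l$ elements has the law at time $t$ of the process with $l$ particles, started from a uniformly chosen subset of $X_0$ with $l$ elements.\label{P3}
\end{enumerate}
The last property holds because $X_t$ can be realized as the image of $X_0$ under a random product of transpositions that does not depend on $X_0$ or on $k$.

We also need the fact that $H_j$ is damped at a rate proportional to $j$. This is a form of the comparison of Alon and Kozma \cite{AK}, see also Hermon and Salez \cite{HS}. Since we need it for arbitrary rates, their argument is adapted in Appendix~\ref{app:octopus}.

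\begin{prop}\label{octopus}
For $0\leq j\leq k\leq n/2$, $f\in H_j$ and $t\geq0$, we have $P_tf\in H_j$ and
$$\|P_tf\|_2\leq e^{-jt/(16\tau)}\|f\|_2.$$
\end{prop}

For a deterministic initial configuration, $\|h_j\|_2^2$ is the dimension of $H_j$, which is of order $n^j$ for fixed $j$. Used alone, Proposition~\ref{octopus} therefore requires a time of order $\tau\log n$, which is the bound of \cite{Oliveira}. Proposition~\ref{levels} removes the logarithm once the first two intensity functions are under control.

\begin{prop}\label{finish}
Let $k\leq n/2$ and let $\mu$ be an SR law on $\Omega_k$ with $\chi(\mu)\leq1$ and $\beta(\mu)\leq10$. Then, for all $s\geq0$,
$$\Big\|\frac{\mu P_{64\tau+s}}{\pi_k}-1\Big\|_2\leq e^{-\lambda s}.$$
\end{prop}

\begin{proof}
By Proposition~\ref{octopus}, and Proposition~\ref{levels} with $\theta=e^{-8}$,
$$\Big\|\frac{\mu P_{64\tau}}{\pi_k}\Big\|_2^2\leq\sum_{j=0}^ke^{-8j}\|h_j\|_2^2\leq\frac{\exp(4e^{-6})}{1-40e^{-5}}\leq2.$$
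This is the claim for $s=0$. The general case follows from \ref{P2}.
\end{proof}

We can now prove Oliveira's conjecture. The mixing time of independent walks only provides $\ell^1$ information on the intensity functions, while $\chi$ and $\beta$ are $\ell^2$ quantities. We pass from one to the other by a conditioning that preserves the SR property.

\begin{theo}\label{main}
For every connected weighted graph, every $1\leq k\leq n-1$ and every $\eps\in(0,1/4]$,
$$\tex_k(\eps)\leq3\,\tau\big((\eps/k)^4\big)+64\,\tau\leq148\,\trw_k(\eps).$$
\end{theo}

\begin{proof}
The second inequality follows from Lemma~\ref{independent}, since $3\cdot28+64=148$. The first is obvious for $k=1$. Exchanging particles and holes gives $\tex_k=\tex_{n-k}$, and the middle term is non-decreasing in $k$. We may therefore assume $2\leq k\leq n/2$. Set $\delta:=(\eps/k)^4$ and $t_0:=\tau(\delta)$. We have $k^3\delta\leq1/512$ and, by \eqref{standard}, $e^{-\lambda t_0}\leq2\delta$.

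\medskip
\underline{First step: Two particles.} We show that
\begin{equation}\label{two}
d_2(2t_0)\leq7\delta.
\end{equation}
Start two particles from $\{a,b\}$. Their intensity at time $t_0$ is $q_i:=p_{t_0}(a,i)+p_{t_0}(b,i)$. The probability that one of them lies in $B:=\{i:q_i>4/n\}$ is at most
$$\sum_{i\in B}q_i\leq2\sum_i(q_i-2/n)^+\leq4\delta.$$
By \ref{P1} and \eqref{negcor}, a pair $\{i,j\}$ disjoint from $B$ has probability at most $q_iq_j\leq16/n^2\leq8\pi_2(\{i,j\})$. The density at time $t_0$ is thus a sum $g+g'$ of non-negative functions, where $g'$ has mean at most $4\delta$ and $g\leq8$, whence $\|g\|_2^2\leq8$. We apply \ref{P2} to $g$ minus its mean. The distance to $\pi_2$ at time $2t_0$ is then at most $4\delta+\frac12\sqrt8\,e^{-\lambda t_0}\leq7\delta$.

\medskip
\underline{Second step: Control of the intensity functions.} Let $x\in\Omega_k$ and $\mu:=P_{2t_0}(x,\cdot)$. By \ref{P3} and \eqref{two}, a uniformly chosen point and a uniformly chosen pair of a sample of $\mu$ have laws within $\delta$ of $\pi_1$ and within $7\delta$ of $\pi_2$, respectively. Let $D$ be the set of vertices where the intensity $\rho_1^\mu$ of $\mu$ exceeds $2\rho$. Then
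$$\mu(N(D)>0)\leq2\sum_i(\rho_1^\mu(i)-\rho)^+\leq2k\delta\leq\frac12.$$
Let $\nu$ be $\mu$ conditioned on $\{N(D)=0\}$. This law is SR and $\|\mu-\nu\|_{\TV}\leq2k\delta$. From now on $\rho_1$, $\rho_2$ and $C$ refer to $\nu$. We have $\rho_1\leq4\rho$ everywhere, hence $0\leq C(i,j)\leq16\rho^2$ by \eqref{negcor}.

Under $\nu$, the law of a uniformly chosen point is within $(2k+1)\delta\leq3k\delta$ of $\pi_1$, and that of a uniformly chosen pair is within $(2k+7)\delta\leq6k\delta$ of $\pi_2$. The second intensity of $\pi_k$ being $\rho^2-\bar C$, we obtain
$$\sum_i|\rho_1(i)-\rho|\leq6k^2\delta,\qquad\sum_{i\neq j}|\rho_2(i,j)-(\rho^2-\bar C)|\leq12k^3\delta.$$
As $|\rho_1-\rho|\leq3\rho$, the first bound gives $\chi(\nu)\leq18k^2\delta\leq1$. It also gives $\sum_{i,j}|\rho_1(i)\rho_1(j)-\rho^2|\leq12k^3\delta$, so that
$$\sum_{i\neq j}|C(i,j)-\bar C|\leq24k^3\delta.$$
By \eqref{sumrule} we have $\sum_{i,j}C(i,j)\leq k$. Together with \eqref{cbar}, this yields
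$$\|C\|_{\HS}^2\leq\bar C\sum_{i\neq j}C(i,j)+16\rho^2\sum_{i\neq j}|C(i,j)-\bar C|\leq\rho^2(1+384k^3\delta)\leq2\rho^2.$$
Thus $\beta(\nu)\leq\sqrt2$.

\medskip
\underline{Third step: Conclusion.} Proposition~\ref{finish} applies to $\nu$ with $s=t_0$, and gives
$$\|P_{3t_0+64\tau}(x,\cdot)-\pi_k\|_{\TV}\leq\|\mu-\nu\|_{\TV}+\tfrac12e^{-\lambda t_0}\leq(2k+1)\delta\leq\eps.\qedhere$$
\end{proof}

Two remarks clarify the scope of this theorem.
\begin{itemize}
\item[i)] Since $d_1(t)\leq\sqrt n\,e^{-\lambda t}$, we get $\tex_k(\eps)=O(\lambda^{-1}\log(n/\eps))$ with a universal constant. On expanders of bounded degree with unit rates, the mixing time is $O(\log n)$ for all $k$, where \cite{HP} gives $O(\log n\log\log n)$.
\item[ii)] The same question is asked in \cite{Oliveira} for the interchange process, in which the particles are labelled. Our proof relies on \ref{P1} and does not apply to that process.
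\end{itemize}

\section{Application to the cutoff phenomenon}\label{sec:cutoff}

We now determine the mixing time up to an additive error. The error is expressed through the uniform mixing time of the walk,
$$\tau_\infty:=\inf\big\{t\geq0:\ |np_t(i,j)-1|\leq1/2\text{ for all }i,j\in V\big\}.$$
The defining bound remains true for all $t\geq\tau_\infty$, and $\lambda^{-1}\log2\leq\tau\leq\tau_\infty$ by \eqref{standard}.

\subsection{Mixing time from a given configuration}

For $x\in\Omega_k$, the intensity of the process started from $x$ is $\rho_{1,t}(i)=\sum_{a\in x}p_t(a,i)$. We define
$$\chi_x(t):=\frac1\rho\sum_i(\rho_{1,t}(i)-\rho)^2,\qquad T(x):=\inf\{t\geq0:\chi_x(t)\leq1\}.$$
These quantities only involve the heat equation on the graph. They satisfy
\begin{equation}\label{heat}
\chi_x(t+s)\leq e^{-2\lambda s}\chi_x(t)\quad\text{for }s,t\geq0,\qquad\qquad|\rho_{1,t}(i)-\rho|\leq\rho/2\quad\text{for }t\geq\tau_\infty.
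\end{equation}
Let $t(x,\eps):=\inf\{t\geq0:\|P_t(x,\cdot)-\pi_k\|_{\TV}\leq\eps\}$.

\begin{theo}\label{sharp}
For every connected weighted graph, every $1\leq k\leq n/2$, $x\in\Omega_k$ and $s\geq0$,
\begin{equation}\label{L2}
\Big\|\frac{P_{T(x)+65\tau_\infty+s}(x,\cdot)}{\pi_k}-1\Big\|_2\leq e^{-\lambda s}.
\end{equation}
Moreover, for all $\eps\in(0,1)$,
\begin{equation}\label{window}
-\tau_\infty-\frac1{2\lambda}\log\frac{20}{1-\eps}\ \leq\ t(x,\eps)-T(x)\ \leq\ 65\tau_\infty+\frac1\lambda\log\frac1\eps.
\end{equation}
\end{theo}

\begin{proof}
Let $\rho_{2,t}$ and $C_t$ be associated with the SR law $\mu_t:=P_t(x,\cdot)$. We view them as functions on $\Omega_2$.

\medskip
\underline{First step: Upper bounds.} Applying $L_k$ to $\eta_i\eta_j$ shows that $\partial_t\rho_{2,t}=L_2\rho_{2,t}$. Let $g_t(i,j):=\rho_{1,t}(i)\rho_{1,t}(j)$. Its derivative consists of the terms of $L_2g_t$ and of the two terms coming from the edge $\{i,j\}$, which add up to $w_{ij}(\rho_{1,t}(i)-\rho_{1,t}(j))^2$. Hence
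$$\partial_tC_t(i,j)=L_2C_t(i,j)+w_{ij}\,(\rho_{1,t}(i)-\rho_{1,t}(j))^2.$$
Write $T=T(x)$. By Duhamel's formula,
$$C_{T+\tau_\infty}=P^{(2)}_{\tau_\infty}C_T+R,\qquad\text{with }R\geq0.$$
We bound the two terms separately, as symmetric matrices with zero diagonal.

By \eqref{sumrule}, $\sum_{i\neq j}C_t(i,j)=k(1-\rho)-\rho\chi_x(t)$. As $P^{(2)}_{\tau_\infty}$ preserves sums,
$$\|R\|_{\HS}\leq\sum_{i\neq j}R(i,j)=\rho\,\big(\chi_x(T)-\chi_x(T+\tau_\infty)\big)\leq\rho.$$
Next, two particles started from any pair have intensity at most $3/n$ at time $\tau_\infty$. By \ref{P1} and \eqref{negcor}, all the entries of $P^{(2)}_{\tau_\infty}$ are at most $9/n^2$. Since $\sum_{a<b}C_T(a,b)\leq k/2$, the entries of $P^{(2)}_{\tau_\infty}C_T$ lie in $[0,9\rho/(2n)]$, and so $\|P^{(2)}_{\tau_\infty}C_T\|_{\HS}\leq9\rho/2$.

We have shown that $\beta(\mu_{T+\tau_\infty})\leq11/2$, and $\chi(\mu_{T+\tau_\infty})\leq1$ by \eqref{heat}. Proposition~\ref{finish} and $\tau\leq\tau_\infty$ give \eqref{L2}, which implies the upper bound in \eqref{window}.

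\medskip
\underline{Second step: Lower bound.} We use a linear statistic, as in \cite{Wilson,Salez}. Let $t\geq\tau_\infty$, $u_i:=\rho_{1,t}(i)-\rho$ and $F:=\sum_iu_i\eta_i$. For any law on $\Omega_k$ with $C\geq0$, identity \eqref{sumrule} gives
$$\var(F)=\sum_{i<j}C(i,j)(u_i-u_j)^2\leq2\sum_i\rho_1(i)u_i^2.$$
Under $\pi_k$, the variable $F$ thus has mean $0$ and variance at most $2\rho^2\chi_x(t)$. Under $\mu_t$, it has mean $\rho\chi_x(t)$ and, by \eqref{heat}, variance at most $3\rho^2\chi_x(t)$. If $\chi_x(t)>0$, Chebyshev's inequality for the event $\{F\geq\rho\chi_x(t)/2\}$ yields
$$\|\mu_t-\pi_k\|_{\TV}\geq1-\frac{20}{\chi_x(t)}.$$
For $t=t(x,\eps)+\tau_\infty$ we deduce $\chi_x(t)\leq20/(1-\eps)$. By \eqref{heat}, $T(x)\leq t+(2\lambda)^{-1}\log(20/(1-\eps))$, which is the lower bound in \eqref{window}.
\end{proof}

\subsection{Worst initial configuration and examples}

Lemma~\ref{worst} shows that $\max_xT(x)$ is within $\tau_\infty$ of $(2\lambda)^{-1}\log k$. Taking the maximum over $x$ in \eqref{window}, we obtain the following formula.

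\begin{corr}\label{cutoff}
For every connected weighted graph, every $1\leq k\leq n/2$ and every $\eps\in(0,1)$,
$$-2\tau_\infty-\frac1{2\lambda}\log\frac{20}{1-\eps}\ \leq\ \tex_k(\eps)-\frac{\log k}{2\lambda}\ \leq\ 66\tau_\infty+\frac1\lambda\log\frac1\eps.$$
In particular, along any sequence of graphs and particle numbers with $\lambda\tau_\infty=o(\log k)$, there is cutoff: $\tex_k(\eps)\sim(2\lambda)^{-1}\log k$ for all $\eps\in(0,1)$.
\end{corr}

Here are some consequences. In the first two, the rates are equal to $1$ on the edges, $\eps$ is fixed and $k\leq n/2$.
\begin{itemize}
\item On the torus $(\Z/\ell\Z)^d$ with $d$ fixed, $\lambda=2(1-\cos(2\pi/\ell))$ and $\tau_\infty=O(\ell^2)$. Uniformly in $k$,
$$\tex_k(\eps)=\frac{\ell^2}{8\pi^2}\log k+O(\ell^2).$$
For $d=1$ this is the result of \cite{Lacoin2}. On the box $\{1,\dots,\ell\}^d$, the same holds with $2\pi^2$ in place of $8\pi^2$.
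\item On the hypercube $\{0,1\}^d$, $\lambda=2$ and $\tau_\infty=O(\log d)$. Hence $\tex_k(\eps)=\frac14\log k+O(\log d)$, and cutoff occurs whenever $\log k/\log d\to\infty$.
\item By symmetry of the semigroup, $\max_{x,y}|P_{2t}(x,y)/\pi_k(y)-1|=\max_x\|P_t(x,\cdot)/\pi_k-1\|_2^2$. It follows from \eqref{L2}, Lemma~\ref{worst} and Corollary~\ref{cutoff} that, on every graph, the uniform mixing time of the exclusion process with $k\leq n/2$ particles is $\lambda^{-1}\log k+O(\tau_\infty)$.
\end{itemize}
On expanders of bounded degree, $\lambda\tau_\infty$ is of order $\log n$, and Corollary~\ref{cutoff} does not decide whether cutoff occurs.

\appendix

\section{Proof of Proposition~\ref{octopus}}\label{app:octopus}

The space $H_j$ is invariant under transpositions, hence under $L_k$ and $P_t$. Fix $f\in H_j$ and write $\mathcal E_{il}=\mathcal E_{il}(f)$, with $\mathcal E_{ii}=0$. For a symmetric matrix $a$, put $\mathcal D(a):=\sum_{i<l}a(i,l)\mathcal E_{il}$. The Dirichlet form of $L_k$ at $f$ is $\mathcal D(w)$, so it suffices to prove that $\mathcal D(w)\geq j\|f\|_2^2/(16\tau)$.

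The octopus inequality \cite[Theorem 2.3]{CLR} states that, for $v\in V$ and non-negative numbers $(q_i)_{i\neq v}$,
$$\sum_{\substack{i<l\\ i,l\neq v}}q_iq_l\,\mathcal E_{il}\leq\Big(\sum_{i\neq v}q_i\Big)\sum_{i\neq v}q_i\,\mathcal E_{vi}.$$
It is proved there for functions of a permutation, of which functions on $\Omega_k$ are a special case. If $q$ is a probability vector on $V$, adding $q_v\sum_iq_i\mathcal E_{vi}$ to both sides gives
$$\sum_{i<l}q_iq_l\,\mathcal E_{il}\leq\sum_iq_i\,\mathcal E_{vi}.$$
We take $q=p_t(v,\cdot)$ and sum over $v$, which yields $\mathcal D(p_{2t})\leq2\mathcal D(p_t)$. Since $p_s(i,l)/s\to w_{il}$ as $s\to0$ for $i\neq l$, iteration gives
\begin{equation}\label{doubling}
\mathcal D(p_t)\leq\lim_{m\to\infty}2^m\mathcal D(p_{t/2^m})=t\,\mathcal D(w).
\end{equation}

Any two rows of $p_\tau$ are within $1/2$ of each other in total variation. By the Cauchy--Schwarz inequality,
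$$np_{2\tau}(i,l)=n\sum_vp_\tau(i,v)p_\tau(l,v)\geq\Big(\sum_v\min\{p_\tau(i,v),p_\tau(l,v)\}\Big)^2\geq\frac14.$$
Combining this with \eqref{doubling}, \eqref{BL} and $j\leq n/2$, we get
$$\mathcal D(w)\geq\frac{\mathcal D(p_{2\tau})}{2\tau}\geq\frac{j(n+1-j)}{8n\tau}\|f\|_2^2\geq\frac j{16\tau}\|f\|_2^2,$$
as required.

\section{Auxiliary results}

\begin{lem}\label{independent}
For all integers $k,m\geq1$ and all $\eps\in(0,1/4]$,
$$\tau\leq\trw_k(\eps)\qquad\text{and}\qquad\tau\big((\eps/k)^m\big)\leq7m\,\trw_k(\eps).$$
\end{lem}

\begin{proof}
Let $t:=\trw_k(\eps)$ and $a:=d_1(t)$. Projecting on one coordinate shows that $a\leq\eps$, which gives the first claim.

Choose $i\in V$ and $A\subset V$ such that $p_t(i,A)-|A|/n=a$, and start all $k$ walks from $i$. Consider the event that at least $k(|A|/n+a/2)$ of them lie in $A$. By Hoeffding's inequality, its probability is at least $1-e^{-ka^2/2}$ at time $t$, and at most $e^{-ka^2/2}$ at equilibrium. Hence $1-2e^{-ka^2/2}\leq1/4$, so that $a^2\leq2/k$. As $2a\leq1/2$, we have $(2a)^5\leq a^2/2\leq1/k$ and $(2a)^2\leq4\eps^2\leq\eps$. By \eqref{standard}, $d_1(7mt)\leq(2a)^{7m}\leq(\eps/k)^m$.
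\end{proof}

\begin{lem}\label{worst}
For $1\leq k\leq n/2$,
$$\Big|\max_{x\in\Omega_k}T(x)-\frac{\log k}{2\lambda}\Big|\leq\tau_\infty.$$
\end{lem}

\begin{proof}
By \eqref{heat}, $\chi_x(\tau_\infty)\leq k$ and therefore $T(x)\leq\tau_\infty+(2\lambda)^{-1}\log k$ for every $x$.

For the lower bound, let $\phi$ be a real eigenfunction of $-L_1$ with eigenvalue $\lambda$. It has mean zero, and we normalize it by $\sum_i|\phi(i)|=n$. Its positive and negative parts $\phi^+$ and $\phi^-$ then both have average $1/2$. For all $i$,
$$e^{-\lambda\tau_\infty}|\phi(i)|=\Big|\sum_j\big(p_{\tau_\infty}(i,j)-1/n\big)\phi(j)\Big|\leq\frac12,$$
so that $\sum_i\phi(i)^2\leq ne^{\lambda\tau_\infty}/2$.

Let $x$ consist of $k$ vertices where $\phi$ is largest. We claim that $\sum_{i\in x}\phi(i)\geq k/2$. If $\phi\geq0$ on $x$, this is the sum of the $k$ largest values of $\phi^+$, hence at least $k/2$. Otherwise $\phi<0$ outside $x$. The sum then equals that of the $n-k$ largest values of $\phi^-$, hence is at least $(n-k)/2\geq k/2$.

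For this configuration, $\sum_i(\rho_{1,t}(i)-\rho)\phi(i)=e^{-\lambda t}\sum_{i\in x}\phi(i)\geq e^{-\lambda t}k/2$. The Cauchy--Schwarz inequality gives
$$\chi_x(t)\geq\frac{e^{-2\lambda t}k^2/4}{\rho\,ne^{\lambda\tau_\infty}/2}=\frac k2\,e^{-2\lambda t-\lambda\tau_\infty}.$$
Thus $T(x)\geq(2\lambda)^{-1}\log(k/2)-\tau_\infty/2$, and the result follows from $\lambda^{-1}\log2\leq\tau_\infty$.
\end{proof}

\end{document}
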